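\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\pq}{\preccurlyeq}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{On the mean square of the error term and the second moment
for automorphic $L$-functions of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $GL(d)$ over $\mathbb Q$.
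For every $d\ge4$ we obtain a power saving over the classical bound $T^{d/2+\ve}$
for the second moment of $L(1/2+it,\pi)$. The saving tends to $1/4$ as $d\to\infty$.
It follows that the classical exponent $3-4/d$ for the mean square of the error term
can be lowered in all these degrees. We also prove
$L(1/2+it,\pi)\ll (1+|t|)^{\frac d4-\frac{d-2}{8d-4}+\ve}$ for $d\ge3$, a subconvex
bound whose saving tends to $1/8$. All results are unconditional.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The error term in the summatory function of the coefficients of an $L$-function of
degree $d$ is expected to have average size $y^{(d-1)/2d}$. In degree two this follows
from Vorono\"{\i}'s formula. Tong \cite{To} proved an asymptotic formula for the mean
square in the case of $\zeta^3(s)$.

Cao, Tanigawa and Zhai \cite{CTZ} extended Tong's formula to a large class of Dirichlet
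series, under a hypothesis on their second moment in the critical strip; see also the
survey \cite{Zh}. This second moment is the real difficulty. To our knowledge, no power
saving over its classical bound has been available for all automorphic $L$-functions
of any given degree $d\ge4$. In this paper we prove such a saving in every one of these degrees.

\subsection{Automorphic $L$-functions}

Throughout, $\pi$ is a fixed unitary cuspidal automorphic representation of
$GL_d(\mathbb A_{\mathbb Q})$, of any conductor, and
$$
L(s)=\sum_{m\ge1}\frac{\lambda(m)}{m^s},\qquad E(y)=\sum_{m\le y}\lambda(m)-L(0).
$$
Implied constants may depend on $\pi$. Rankin--Selberg theory gives
$\sum_{m\le y}|\lambda(m)|^2\ll y^{1+\ve}$. For $d\ge3$ this and the functional equation give
\begin{equation}\label{classical}
\int_0^T|L(\tfrac12+it)|^2dt\ll T^{d/2+\ve},\qquad
\int_1^T|E(y)|^2dy\ll T^{3-4/d+\ve};
\end{equation}
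see Chandrasekharan and Narasimhan \cite{CN} and de Roton \cite{Ro}.

For forms on $SL_3(\Z)$ the first bound was improved by Pal \cite{Pa}, and then to
$T^{4/3+\ve}$ by Dasgupta, Leung and Young \cite{DLY}. The distribution of the error term
in degree three is studied by Yu \cite{Yu}. For the sixth moment of $\zeta(s)$, see
de Faveri and Pandey \cite{FP}. For general $d$, Nelson \cite{Ne} proved
$L(1/2+it)\ll (1+|t|)^{d/4-\delta}$ with $\delta$ of order $d^{-4}$. That pointwise bound does
not by itself improve \eqref{classical}.

\subsection{Statements of main results}

Put
$$
\kappa_4=\frac{55}{28},\qquad
\kappa_d=\frac d2-\frac{d-4}{4d-2}=\frac{d^2-d+2}{2d-1}\quad(d\ge5).
$$

\begin{thm}\label{t1}
For every $d\ge4$ we have
$$\int_0^T|L(\tfrac12+it)|^2dt\ll T^{\kappa_d+\ve}.$$
\end{thm}

\begin{thm}\label{t2}
We have
$$
\int_1^T|E(y)|^2dy\ll
\begin{cases}T^{2-1/57+\ve},&\text{if } d=4,\\ T^{3-2/\kappa_d+\ve},&\text{if } d\ge5.\end{cases}
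$$
Moreover $\int_0^T|L(\sigma+it)|^2dt\ll T^{1+\ve}$ for $\sigma\ge1-1/(2\kappa_d)$.
\end{thm}

\begin{thm}\label{t3}
Let $d\ge3$ and $H=T^{1-1/(2d-1)}$. Then
$$\int_T^{T+H}|L(\tfrac12+it)|^2dt\ll T^{\frac d2-\frac{d-2}{4d-2}+\ve}.$$
\end{thm}

\begin{cor}\label{c1}
For every $d\ge3$ we have $L(\tfrac12+it)\ll(1+|t|)^{\frac d4-\frac{d-2}{8d-4}+\ve}$.
\end{cor}

\begin{rem}
Neither the Ramanujan conjecture nor self-duality is assumed. For $d\ge4$ the saving in
Corollary \ref{c1} is at least $1/14$. For $SL_3(\Z)$ stronger results than Theorem \ref{t3}
and Corollary \ref{c1} are known, for instance from \cite{DLY}.
\end{rem}

\begin{rem}
The asymptotic formula of \cite{CTZ} requires the bound $T^{1+\ve}$ on a line
$\sigma<(d+1)/2d$. Theorem \ref{t2} does not reach this line, and we obtain no asymptotic
formula for $d\ge4$. Our results also say nothing about the non-cuspidal
Rankin--Selberg function $L(s,f\otimes f)$.
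\end{rem}

\subsection{A remark on the method}

We write a sum of the $\lambda(m)$ as the integral of a cusp form against a Poincar\'e
series, and we lower the norm of that series by averaging. The idea of thickening a period
and using positivity goes back to Bernstein and Reznikov \cite{BR} and Venkatesh \cite{Ve};
see also \cite{BJN}. We use the localized vectors of Nelson and Venkatesh \cite{NV}. Their
construction in the Kirillov model, and the use of the Rankin--Selberg integral in the cusp,
follow ideas of Nelson \cite{Ne}. We prove the versions that we need.

The Poincar\'e series is grouped according to a lattice vector and a dual lattice vector.
Regarded as polynomials $P,Q$, these satisfy $PQ\approx1\pmod{x^d}$. The terms of the series
vary slowly in modulus along $d-2$ flows, and the derivative of $PQ$ along these flows is
given by the B\'ezout matrix of $P$ and $Q$. The overlap of the terms is therefore governed by a
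resultant. This resultant has mild singularities except where $P$ is constant.
We avoid the constant polynomials by averaging in many short steps.

\subsection{Organization of this paper}

Section 2 states the basic estimate for Dirichlet polynomials and fixes notation.
Sections 3 and 4 contain preliminary lemmas and the counting argument. Test vectors are
constructed in Section 5. The Poincar\'e series is defined in Section 6 and estimated in
Section 7. The theorems are proved in Sections 8 and 9, and Section 10 gives examples.

\section{A mean value estimate for Dirichlet polynomials}

Fix $V\in C_c^\infty(0,\infty)$ and put $S_N(t)=\sum_m\lambda(m)m^{-1/2-it}V(m/N)$.

\begin{thm}\label{t4}
For every $\ve'>0$ there is an $\ve>0$ such that the following hold for $N\le T^{d/2+\ve}$.
\begin{itemize}
\item[{\rm(i)}] If $d\ge3$ and $H=T^{1-1/(2d-1)}$, then
$\int_T^{T+H}|S_N(t)|^2dt\ll T^{\frac{d^2-d+1}{2d-1}+\ve'}$.
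\item[{\rm(ii)}] If $d=4$ and $H=T$, then $\int_T^{T+H}|S_N(t)|^2dt\ll T^{55/28+\ve'}$.
\end{itemize}
\end{thm}

The two cases are treated together. After a bounded shift of $t$, we may assume that the
central character of $\pi$ is trivial on $\R_{>0}$.

\subsection{Parameters}

Put
$$n=d-1,\qquad \rho=\frac{nd}2,\qquad \mu=\sum_{1\le j\le i\le n}\Bigl(i-j+\frac12\Bigr).$$
Fix a large integer $J$, and then $\ve>0$ small in terms of $J$. For $0\le k\le J$ define
\begin{gather*}
\Xi=T^{2/(2d-1)},\quad \Delta=\Xi^{-1/2},\quad \Xi_0=T\Delta,\quad
K=(\Xi_0/\Xi)^{1/J},\quad \Xi_k=\Xi_0K^{-k},\\
r_k=\Xi_k^{-1/2}T^{-\ve},\quad \delta_k=(\Xi/\Xi_k)^{n/2},\quad
R=N^{1/d}\Xi^{-n/2},\quad R'=(2\pi\Delta R)^{-1}.
\end{gather*}
Thus $\Xi_J=\Xi$, $T=\Xi^{n+1/2}$, and in case (i) $H=T\Delta$.

The letter $C$ denotes constants depending only on $d$, not always the same. We take $J$ so
large that every $K^C$ below is at most $\Xi^{1/10}$, and we assume $T^\ve\le K$. Implied
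constants may depend on $J$ and $\ve$. We write $A\pq B$ for $A\ll T^{O(\ve)}B$, where the
constant in the exponent may depend on $J$ but not on $\ve$.

We have $\Xi^\rho\ge T^{6/5}$. If $N\le\Xi^\rho$, the mean value theorem for Dirichlet
polynomials gives the bound $\Xi^\rho T^\ve$, which suffices. So we assume $N>\Xi^\rho$. Then
\begin{equation}\label{RR}
1\le R\le T^\ve\Xi^{1/4},\qquad RR'\asymp\Delta^{-1},\qquad R'^{-2}\ll K^2\Delta .
\end{equation}
Put $\Sigma=R^2$ in case (i) and $\Sigma=R^{5/2}R'$ in case (ii). We shall prove
\begin{equation}\label{goal}
\int_T^{T+H}|S_N(t)|^2dt\pq K^C\,\Sigma\,\Xi^\rho .
\end{equation}
By \eqref{RR} we have $\Sigma\pq\Xi^{1/2}$ in case (i) and $\Sigma\pq\Xi^{7/8}$ in case (ii).
Since $K\le T^{1/J}$, \eqref{goal} implies Theorem \ref{t4}.

\subsection{Groups and automorphic forms}

Let $G=SL_d(\R)$. A matrix of positive determinant is regarded as an element of $G$ after
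multiplication by a positive scalar. Write $e_i$ for the standard row or column vectors,
$E_{ij}$ for the matrix units, and $e(x)=e^{2\pi ix}$. Put
\begin{gather*}
a(y)=\diag(y,1,\dots,1),\qquad D_y=\diag(y^n,\dots,y,1),\\
\eta=\sum_{i\le n}E_{i+1,i},\qquad \ell(X)=\tr(\eta X)=\sum_{i\le n}X_{i,i+1}.
\end{gather*}
Let $U$ be the upper unipotent group, $\psi(u)=e(\ell(u))$, and $U'=\{u\in U:u_{12}=0\}$.
Let $B$ be the group of lower triangular matrices with positive diagonal and last row $e_d$.
It has dimension $\rho$; call its Lie algebra $\mathfrak b$. Let $Z$ be the group of matrices
$1+z_1\eta+\dots+z_n\eta^n$. The product map $U\times B\times Z\to G$ is a
diffeomorphism onto an open set.

Let $q$ be the conductor of $\pi$, let
$\Gamma=\{\gamma\in SL_d(\Z):e_d\gamma\equiv e_d\bmod q\}$, and put $\cX=\Gamma\backslash G$.
For a smooth vector $W$ in the $\psi$-Whittaker model of $\pi_\infty$, let $\varphi_W$ be the
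cusp form on $\cX$ with archimedean component $W$ and the newvector at each finite place.
We use the following known facts.

\begin{itemize}
\item[(F1)] The norm $\|W\|^2=\int_{U_n\backslash GL_n(\R)}|W(\diag(h,1))|^2dh$ is invariant
under $GL_d(\R)$ \cite{Ba}. Hence it is a fixed multiple of $\|\varphi_W\|^2$.
\item[(F2)] Every smooth $(U,\psi)$-equivariant function on the mirabolic subgroup with
compact support modulo $U$ is the restriction of a unique $W$, and $W$ depends continuously
on it \cite[Proposition 5]{Ja}. Also $\sup|\varphi_W|$ is bounded by a Sobolev norm of $W$,
and $|W(g)|$ by such a norm times $\|g\|^{O(1)}$.
\item[(F3)] By the formula for the newvector \cite{Ma}, for $m\ge1$,
$$
\int_{U(\Z)\backslash U}\varphi_W(ug)\,e(-mu_{12}-u_{23}-\dots-u_{nd})\,du
=\frac{\lambda(m)}{m^{n/2}}W(a(m)g).
$$
\end{itemize}

For a measure $\omega$ on $G$ put $F*\omega(g)=\int F(gh^{-1})\,d\omega(h)$. Group elements
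are identified with point masses. Then
\begin{equation}\label{transpose}
\int_\cX(F*\omega)\,\varphi_W=\int_\cX F\,\varphi_{\pi(\omega)W}.
\end{equation}
The symbol $\|\cdot\|$ applied to a function means its $L^2$-norm.

\section{Some preliminary lemmas}

For $g\in G$ let $\mathfrak h(g)$ be the least length of a non-zero vector in either of the
lattices $\Z^dg$ and $g^{-1}\Z^d$.

\begin{lem}\label{cusp}
Suppose that each fixed Sobolev norm of $W$ is $\ll T^{O(1)}$, and that $\|W\|\le A$ with
$A\ge T^{-O(1)}$. Then for $\delta\ll1$,
$$\int_{\{g\in\cX:\ \mathfrak h(g)\le\delta\}}|\varphi_W|^2\pq\delta^dA^2 .$$
\end{lem}

\begin{proof}
For $s>1$ the Rankin--Selberg unfolding \cite{JS} gives
$$
\int_\cX|\varphi_W(g)|^2\sum_{v\in\Z^d\setminus0}|vg|^{-ds}dg=c(s)I(s),\quad
I(s)=\int_{U\backslash GL_d(\R)}|W(g)|^2e^{-\pi|e_dg|^2}|\det g|^sdg,
$$
where $c(s)$ is finite and independent of $W$. By (F1), $I(1)$ is a fixed multiple of
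$\|W\|^2$. For a large fixed $s_0$, $I(s_0)$ is bounded by the square of a Sobolev norm of $W$
\cite{Ja2}. H\"older's inequality gives $I(1+\ve)\pq A^2$. This bounds the part where $\Z^dg$
has a short vector. For the other lattice apply the same argument to $\varphi_W({}^tg^{-1})$,
which lies in $\tilde\pi$ and again has a fixed finite component.
\end{proof}

Polynomials $P,Q$ will be real and of degree at most $n$. For $P(0)\ne0$ define $P^*$ by
$PP^*\equiv1\pmod{x^d}$. Let $\sigma$ be the operator $\sigma P=(P-P(0))/x$. Since
$\sum_{l\ge1}y^{l-1}\sigma^lP=(P(x)-P(y))/(x-y)$, we have
\begin{equation}\label{bez}
\sum_{l=1}^ny^{l-1}\bigl(Q\,\sigma^lP-P\,\sigma^lQ\bigr)(x)
=\frac{P(x)Q(y)-P(y)Q(x)}{x-y}.
\end{equation}
The coefficients of $x^iy^j$, $0\le i,j<n$, form the B\'ezout matrix of $(P,Q)$. Up to sign,
its determinant is the resultant of $P$ and $Q$ as forms of degree $n$.

In case (i) let $M(P)$ be the B\'ezout matrix of $(P,P^*)$ and put $\gamma_0=1$. In case (ii)
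let $M(P)$ be its block with $1\le i,j\le2$ and put $\gamma_0=3/4$. We write $\mathcal R$ for
any region of the form
$$\mathcal R=\{P:\ P(0)\asymp1,\ \ 1\ll|P-P(0)|\ll K^C\}.$$

\begin{lem}\label{res}
For fixed $0<\gamma<\gamma_0$ we have $\int_{\mathcal R}|\det M(P)|^{-\gamma}dP\ll K^C$.
\end{lem}

\begin{proof}
The substitution $P(x)\mapsto sP(tx)$ multiplies $\det M$ by a power of $t$. So it suffices
to take $P(0)=1$ and prove local integrability near each $P\ne1$.

\emph{Case} (i). We first note that $|\Res(f,g)|^{-\gamma}$ is locally integrable on the
space of all pairs of real monic polynomials of given degrees $a\le b$. Indeed, fix a
squarefree $f$. The map from the $a$ lowest coefficients of $g$ to the values of $g$ at the
roots of $f$ is affine, with Jacobian $\asymp|\mathrm{disc}f|^{1/2}$. The resultant is the
product of these values, so the integral over $g$ is $\ll|\mathrm{disc}f|^{-1/2}$. This is
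locally integrable in $f$, as one sees by taking the roots as variables.

Now put $f=y^nP(1/y)$ and $g=y^nP^*(1/y)$. These pairs form the manifold $\mathcal M$ of monic
pairs of degree $n$ with $\deg(fg-y^{2n})<n$, and $\det M=\pm\Res(f,g)$. Fix
$(f_0,g_0)\ne(y^n,y^n)$ in $\mathcal M$. The first $n$ power sums of the roots of $f_0g_0$
vanish, and not all the roots are zero. By Vandermonde's determinant, $f_0g_0$ has more than
$n$ distinct roots.

Let $c$ run over the common complex roots of $f_0$ and $g_0$, with multiplicities $a_c,b_c$.
For $(f,g)$ near $(f_0,g_0)$, let $f_c,g_c$ be the monic factors formed from the roots near $c$.
For small $t_c$ with $t_{\bar c}=\overline{t_c}$, put
$$f_1(y)=\prod_cf_c(y-t_c),\qquad g_1(y)=\prod_cg_c(y-t_c).$$
Then $|\Res(f_1,g_1)|\asymp\prod_c|\Res(f_c,g_c)|\asymp|\Res(f,g)|$. It is therefore enough
to show that $(f,g,t)\mapsto(f_1,g_1)$ is a submersion at $(f_0,g_0,0)$.

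This may be checked over $\mathbb C$. A variation $(\dot f,\dot g)$ is described by the polar
parts of $\dot f/f_0$ and $\dot g/g_0$. It is tangent to $\mathcal M$ exactly when
\begin{equation}\label{tangent}
\dot f/f_0+\dot g/g_0=O(y^{-n-1})\qquad(y\to\infty).
\end{equation}
The variation of $(f_1,g_1)$ is described by the pairs of polar parts at the points $c$, minus
$\dot t_c(a_c,b_c)/(y-c)$. Once it is prescribed, we can still choose freely the residue of
$\dot f/f_0+\dot g/g_0$ at every root of $f_0g_0$; at a common root we do this by choosing
$\dot t_c$. There are more than $n$ such roots, so the $n$ linear conditions \eqref{tangent}
can be met, again by Vandermonde's determinant.

\emph{Case} (ii). Write $P=P_0+P_1$ and $P^*=P_0-P_1$, where $P_1=ax+bx^2+cx^3$ and
$P_0=1+\frac12a^2x^2+abx^3$. The coordinates $(a,b,c)$ have Jacobian $1$, and
$$
M(P)=\begin{pmatrix}2c-a^3&-2a^2b\\-2a^2b&a^2c-2ab^2\end{pmatrix},\qquad
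\det M(P)=a\Phi,
$$
where $\Phi=ac(2c-a^3)-2b^2(2c+a^3)$.

Suppose $a\ne0$ and $\Phi=\partial_b\Phi=0$. Since $2c=-a^3$ would give $\Phi=a^7$, we have
$b=0$. Then $c\in\{0,a^3/2\}$ and $\partial_c\Phi\ne0$. So the zeros with $a\ne0$ are smooth.
On $a=0$ we have $\Phi=-4b^2c$. Near $(0,b,0)$ with $b\ne0$, the functions $a$ and $\Phi$ have
independent differentials. Near $(0,0,c)$ with $c\ne0$, $a\Phi$ is a unit times $a(a\pm b^2)$
in suitable coordinates. Finally, $|a(a\pm b^2)|^{-\gamma}$ is locally integrable for $\gamma<3/4$.
\end{proof}

\section{A counting lemma}

For $\tau=(\tau_2,\dots,\tau_n)\in\R^{d-2}$ put $\sigma_\tau=\sum_l\tau_l\sigma^l$. Let
$\mathcal S$ be the set of pairs $(P,Q)$ such that $P\in\mathcal R$ and
$$PQ\equiv c+O(K^C\Delta)\pmod{x^d}\quad\text{for some }c\in[1,1+H/T].$$
Here the $O$-term is a polynomial with coefficients of the stated size.

\begin{lem}\label{count}
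Let $\mathcal A$ and $\mathcal A'$ be sets of polynomials with mutual distances $\gg1/R$ and
$\gg1/R'$ respectively. Then
$$
\int_{|\tau|\ll1}\#\bigl\{(P,Q)\in\mathcal A\times\mathcal A':
(e^{\sigma_\tau}P,e^{-\sigma_\tau}Q)\in\mathcal S\bigr\}\,d\tau\pq K^C\Sigma .
$$
\end{lem}

\begin{proof}
The maps $e^{\pm\sigma_\tau}$ form a commutative group, and for $|\tau|\ll1$ they preserve the
separation hypotheses. So it suffices to bound the average of the count over $|\tau|\le1/R'$.

A pair which contributes has $P\in\mathcal R$, after a slight enlargement of $\mathcal R$, and
$Q=c_0P^*+O(K^C/R')$ for some $c_0\in[1,1+H/T]$. For given $P$ there are $\ll K^C$ such $Q$ in
case (i), and $\ll K^CR'$ in case (ii). By \eqref{RR},
$$
(e^{\sigma_\tau}P)(e^{-\sigma_\tau}Q)
=PQ+c_0\sum_{l=2}^n\tau_l\bigl(P^*\sigma^lP-P\sigma^lP^*\bigr)+O(K^C\Delta).
$$
Let $s_i$ be the singular values of $M(P)$, and put $\omega(P)=\prod_i(1+Rs_i)^{-1}$.

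In case (ii), \eqref{bez} shows that the conditions on the coefficients of $x$ and $x^2$ confine
$M(P)\tau$ to a ball of radius $O(K^C\Delta)$. Since $\Delta R'\asymp1/R$, the proportion of
admissible $\tau$ is $\ll K^C\omega(P)$.

In case (i) we have $c=1+O(\Delta)$, so $M(P)(0,\tau)$ is confined to such a ball. The same is
then true of $M(P)(\tau_1,\tau)$ for all $|\tau_1|\le\Delta$. These $\tau_1$ form a proportion
$\gg1/R$ of the range $|\tau_1|\le1/R'$. Hence the proportion of admissible $\tau$ is
$\ll K^CR\,\omega(P)$.

Singular values are Lipschitz functions of the matrix. So $\omega$ changes by a bounded factor
on balls of radius $K^{-C}/R$. If $M$ has size $p\times p$, then Lemma \ref{res} gives
$$
\sum_{P\in\mathcal A\cap\mathcal R}\omega(P)
\ll K^CR^d\int_{\mathcal R}\bigl(R^p|\det M(P)|\bigr)^{-\gamma}dP\ll K^CR^{d-p\gamma}.
$$
Take $\gamma=\gamma_0-\ve$. The total is $\pq K^CR^{1+d-n}=K^CR^2$ in case (i), and
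$\pq K^CR'R^{4-3/2}$ in case (ii).
\end{proof}

\section{The test vectors}

\subsection{A localized Whittaker function}

\begin{lem}\label{local}
There is a $W$ with $\|W\|^2\ll\Xi^{-\mu}$, each of whose Sobolev norms is $\ll T^{O(1)}$, such that
$$W(D_\Xi bz)=1+O(T^{-\ve})$$
for $b\in B$ and $z\in Z$ with $b-1\ll r_J$ and $z-1\ll T^{-\ve}$.
\end{lem}

\begin{proof}
For $\phi\in C_c^\infty(\mathfrak b)$ use (F2) to define $W_\phi$ by
$$W_\phi\bigl(uD_\Xi(1+\Xi^{-1/2}X)\bigr)=\psi(u)\phi(X)\qquad(u\in U,\ X\in\mathfrak b),$$
and by $W_\phi=0$ on the rest of the mirabolic subgroup. Let $\cK$ be the class of such vectors,
where $\phi$ may depend on $\Xi$ but stays in a bounded subset of $C_c^\infty$. On $\cK$ we have
$\|W_\phi\|^2\ll\Xi^{-\mu}$. By (F2) applied to $\pi(D_\Xi)W_\phi$, each Sobolev norm is
$\ll\Xi^{O(1)}$, with an exponent depending only on that norm.

For $Y\in\mathfrak{gl}_d$ put $\tilde Y=\Xi^{-1/2}(\pi(Y)-2\pi i\Xi\ell(Y))$. Let $\mathfrak p$
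consist of the matrices with last row zero. If $Y\in\mathfrak p$, $b=1+\Xi^{-1/2}X$, and $Y'$ is
the lower triangular part of $bYb^{-1}$, then
$$\pi(Y)W_\phi(D_\Xi b)=2\pi i\Xi\,\ell(bYb^{-1})\phi(X)+\Xi^{1/2}\partial_{Y'b}\phi(X).$$
Hence $\tilde Y\cK\subset\cK$ for $Y\in\mathfrak p$.

Identify $\mathfrak{gl}_d$ with its dual by the trace form, and write
$\det(y-\xi)=y^d+\sum_kc_k(\xi)y^{d-k}$. The symmetrization of $c_k$ is central in the
enveloping algebra, so it acts by a fixed scalar. We have $c_k(\eta)=0$, and the gradient of
$c_k$ at $\eta$ is $-\eta^{k-1}$. Substitute $\pi(Y)=2\pi i\Xi\ell(Y)+\Xi^{1/2}\tilde Y$.
The terms of degree $l$ in the $\tilde Y$ carry the factor $\Xi^{k-l/2}$. Dividing by
$\Xi^{k-1}$, we get
\begin{equation}\label{casimir}
\pi(\eta^{k-1})=\mathcal Q_k\qquad(1\le k\le d),
\end{equation}
where $\mathcal Q_k$ is a polynomial in the $\tilde E_{ij}$ with bounded coefficients.
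By multilinearity of the determinant, each monomial contains at most one factor $\tilde E_{dj}$.
We move that factor to the left, using
$[\tilde X,\tilde Y]=\Xi^{-1/2}\widetilde{[X,Y]}+2\pi i\ell([X,Y])$. Since
$\eta^{k-1}-E_{d,d+1-k}\in\mathfrak p$ and $\ell(\eta^{k-1})=0$, we obtain
$$\tilde E_{dj}\cK\subset\cK+\Xi^{-1/2}\sum_i\tilde E_{di}\cK .$$
By iteration, every $\tilde Y$ preserves $\cK$ up to an error which is $O(\Xi^{-A})$ in any
given Sobolev norm, for any given $A$. By \eqref{casimir} the same holds for the operators
$\pi(\eta^j)$ themselves.

Take $W=W_\phi$ with a fixed $\phi$ satisfying $\phi(0)=1$. Write $z=\exp Y$, where $Y$ is a
combination of $\eta,\dots,\eta^n$ with coefficients $O(T^{-\ve})$. Then
$\pi(Y)^lW\in T^{-l\ve}\cK$, up to errors as above. Taylor's formula to a sufficiently high
order gives $\pi(z)W\in W+T^{-\ve}\cK$, again up to such an error. Now evaluate at $D_\Xi b$
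and use (F2).
\end{proof}

\subsection{The averaging measures}

By a bump of radius $r$ we mean a probability measure whose density, in exponential
coordinates, is proportional to $\omega(X/r)$ for a fixed non-negative $\omega\in C_c^\infty$.
Let $\beta_k$ be a bump of radius $r_k$ on $B$, and let $\nu$ be a bump of radius $T^{-\ve}$
on $Z$. Let $h_k$ be a bump of radius $r_k$ on $G$, multiplied at $\exp X$ by
$e(-\Xi_k\ell(X))$. With $W$ as in Lemma \ref{local}, put
\begin{gather*}
W_J=W,\qquad W_k=\pi(D_K^{-1}*\beta_{k+1}*\nu*h_{k+1})W_{k+1},\\
W^*=\pi(D_{\Xi_0}*\beta_0*\nu*h_0)W_0,\qquad V^*(y)=W^*(a(y)).
\end{gather*}
All these vectors have Sobolev norms $\ll T^{O(1)}$.

\begin{lem}\label{weight}
For $y-1\ll r_0$ we have $V^*(y)=1+O(T^{-\ve})$ and $V^{*(l)}(y)\ll_l r_0^{-l}$.
\end{lem}

\begin{proof}
Call $bz$ \emph{$k$-small} if $b\in B$, $z\in Z$, $b-1\ll r_k$ and $z-1\ll T^{-\ve}$.
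A product of two $k$-small elements is $k$-small. Conjugation $g\mapsto D_KgD_K^{-1}$ takes
$k$-small elements to $(k+1)$-small ones.

Let $bz$ be $k$-small and let $X\ll r_k$. Factor $b\exp(zXz^{-1})=1+O(r_k)$ according to $UBZ$.
This gives $bz\exp X=ub'z'$, where $u\in U$ and $b'z'$ is $k$-small. Since $\ell$ vanishes on
lower triangular matrices and $\ell(zXz^{-1})=\ell(X)$, we have $\ell(u)=\ell(X)+O(r_k^2)$. Hence
$$\psi(D_{\Xi_k}uD_{\Xi_k}^{-1})=e(\Xi_k\ell(X))+O(T^{-2\ve}).$$

Apply this for $k=0,1,\dots,J$ in turn, and then use Lemma \ref{local}. If
$g_k=b_kz_k\exp X_k$ with $b_kz_k$ $k$-small and $X_k\ll r_k$, we find
$$
W(D_{\Xi_0}g_0D_K^{-1}g_1\cdots D_K^{-1}g_J)=\prod_ke(\Xi_k\ell(X_k))+O(T^{-\ve}).
$$
The matrix $a(y)$ commutes with $D_{\Xi_0}$ and can be absorbed in $b_0$. The phases cancel
those of the $h_k$, which proves the first assertion. For the second, substitute
$b_0\mapsto a(y)^{-1}b_0$ and differentiate the density of $\beta_0$.
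\end{proof}

Let $\partial_Y$ denote right differentiation along $Y\in\mathfrak{sl}_d$. At step $k$ put
$$\hat Y=\Xi_k^{-1/2}\bigl(\partial_Y+2\pi i\Xi_k\ell(Y)\bigr).$$
Let $\|F\|_{k,m}$ be the sum of the norms $\|\hat Y_1\cdots\hat Y_lF\|$ with $0\le l\le m$ and
$Y_i$ in a fixed basis. Let $\beta_k'$ and $\nu'$ be the images of $\beta_{k+1}$ and $\nu$ under
$g\mapsto D_K^{-1}gD_K$. Call $g\in G$ \emph{distant} if
$$g=z\bigl(1+O(K^C\Delta)\bigr),\qquad z\in Z,\qquad 1\ll|z-1|\ll K^C.$$
The inverse of a distant element is distant.

\begin{lem}\label{avg}
Let $F$ be smooth and compactly supported on the quotient of $G$ on the left by any discrete
subgroup. Then for fixed $m$,
\begin{align}
\|F*h_k\|_{k,m}&\pq\|F\|,\label{av1}\\
\|F*\beta_k'\|^2&\pq K^{-\mu}\|F\|_{k,d^2}^2,\label{av2}\\
\|F*\beta_k'*\nu'\|^2&\pq K^{-\mu-\rho}\|F\|_{k,d^2}^2
+\sup_{g\ \mathrm{distant}}|\langle F*g,F\rangle|.\label{av3}
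\end{align}
Moreover $\|W_k\|^2\pq K^C\Xi_k^{-\mu}$.
\end{lem}

\begin{proof}
We have $\hat Y(F*h_k)=F*\hat Yh_k$. On the support of $h_k$, the derivative of
$\ell(\log g)$ along $Y$ is $\ell(Y)+O(r_k)$. So $\hat Y_1\cdots\hat Y_lh_k$ has $L^1$-norm
$O(T^{l\ve})$, which proves \eqref{av1}.

No non-zero element of $\mathfrak b$ commutes with $\eta$. Hence for $b\in B$ near $1$ there is
a unit vector $Y$ such that $t=2\pi\Xi_k^{1/2}\ell(bYb^{-1}-Y)$ satisfies
$|t|\gg\Xi_k^{1/2}|b-1|$. The operator $\hat Y$ is skew-symmetric, and
$(\hat Y+it)(F*b)=(\widehat{bYb^{-1}}F)*b$. Expanding $(it)^m=((\hat Y+it)-\hat Y)^m$, we get
$$\langle F*b,F\rangle\ll(1+\Xi_k^{1/2}|b-1|)^{-m}\|F\|_{k,m}^2 .$$
The measure $\beta'_k$ is supported in $1+O(K^C\Delta)$ and has density
$\pq\Xi_k^{\rho/2}K^{-\mu}$. Taking $m=d^2>\rho$ gives \eqref{av2}.

For \eqref{av3}, expand the square as an average over pairs $z,z'$ distributed by $\nu'$.
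The pairs with $|zz'^{-1}-1|\le1$ have probability $\pq K^{-(1+\dots+n)}=K^{-\rho}$, and each
contributes at most $\|F*\beta_k'\|^2$. Every other pair contributes an average of
$\langle F*g,F\rangle$ over elements $g=bzz'^{-1}b'^{-1}$, which are distant.

By \eqref{av1} and \eqref{av2}, convolution with $h_l*D_K^{-1}*\beta_{l+1}$ has norm
$\pq K^{-\mu/2}$ on $L^2(\cX)$. By \eqref{transpose} and (F1), the corresponding operator on
$\pi_\infty$ obeys the same bound. For $k<J$ the definition of $W_k$ contains $J-k-1$ such
factors, and the other factors have norm at most $1$. This proves the last assertion.
\end{proof}

\section{The Poincar\'e series}

By duality, the left side of \eqref{goal} equals $|S|^2$, where
$$
S=\sum_mc_m\lambda(m),\qquad c_m=m^{-1/2}V(m/N)\int_T^{T+H}\xi(t)m^{-it}dt
$$
for some $\xi$ with $\|\xi\|=1$. Since $H\le N$, the dual mean value theorem gives
$\sum|c_m|^2\ll1$.

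Take points $N_j\asymp N$ at spacing $r_0N$, and a partition of unity $\chi_j$ on the support
of $V(\cdot/N)$. We require $\chi_j$ to be supported in $|m-N_j|\le r_0N$, with
$\chi_j^{(l)}\ll(r_0N)^{-l}$. Put
$$b_j(\alpha)=\sum_m\frac{c_m\chi_j(m)(m/N)^{n/2}}{V^*(m/N_j)}\,e(-m\alpha).$$
Then $\sum_j\int_0^1|b_j|^2\ll1$. With $\psi'(u)=e(u_{23}+\dots+u_{nd})$, (F3) gives
$$
N^{-n/2}S=\sum_j\int_{U(\Z)\backslash U}b_j(u_{12})\overline{\psi'(u)}\,
\varphi_{W^*}\bigl(ua(N_j)^{-1}\bigr)du .
$$
Both $T\Delta r_0$ and $T\Delta^2$ exceed a positive power of $T$. So by Lemma \ref{weight},
Poisson summation and integration by parts, $b_j(\alpha)\ll T^{-A}$ for every $A$ unless
$\alpha$ is congruent modulo $1$ to a number satisfying
\begin{equation}\label{alpha}
-2\pi N_j\alpha\in[T,T+H]+O(T\Delta).
\end{equation}
We multiply $b_j$ by a smooth cut-off to this range, and regard the result as a compactly
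supported function on $\R$. The sum above becomes $\int\varphi_{W^*}\,d\mathfrak m+O(T^{-A})$,
where $\mathfrak m$ is a compactly supported measure on $U'(\Z)\backslash G$. Put
$$\Psi=\mathfrak m*D_{\Xi_0}*\beta_0*\nu .$$
This is a smooth function, and $\Psi(ug)=\overline{\psi'(u)}\Psi(g)$ for $u\in U'$.

Let $\Gamma'=\{\gamma\in\Gamma:e_d\gamma=e_d,\ \gamma e_2=e_2\}$, which contains $U'(\Z)$.
For $f$ on $\Gamma'\backslash G$ write $\cP f(g)=\sum_{\Gamma'\backslash\Gamma}f(\gamma g)$.
Let $\theta_k$ be the indicator function of $\{\mathfrak h\ge\delta_k\}\subset\cX$, convolved
with a fixed bump. All its right derivatives are bounded. It is supported where
$\mathfrak h\gg\delta_k$, and $1-\theta_k$ is supported where $\mathfrak h\ll\delta_k$.
Define smooth compactly supported functions on $\Gamma'\backslash G$ by
\begin{gather*}
f_0(g)=\sum_{U'(\Z)\backslash\Gamma'}\Psi(\gamma g),\qquad F_k=\theta_k\cdot(f_k*h_k),\\
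f_{k+1}=F_k*D_K^{-1}*\beta_{k+1}*\nu=F_k*\beta_k'*\nu'*D_K^{-1}.
\end{gather*}
By unfolding and \eqref{transpose},
$$
\int\varphi_{W^*}d\mathfrak m=\int_\cX\cP(f_0*h_0)\varphi_{W_0},\qquad
\int_\cX\cP F_k\,\varphi_{W_k}=\int_\cX\cP(f_{k+1}*h_{k+1})\varphi_{W_{k+1}}.
$$
Therefore
\begin{equation}\label{identity}
\frac{S}{N^{n/2}}=\sum_{k<J}\int_\cX(1-\theta_k)\cP(f_k*h_k)\,\varphi_{W_k}
+\int_\cX\cP(f_J*h_J)\,\varphi_{W_J}+O(T^{-A}).
\end{equation}

\subsection{The supports}

At step $k$ we attach to $g\in\Gamma'\backslash G$ the vectors and polynomials
$$
v=\frac{e_dg}{\delta_kR},\quad w=\frac{g^{-1}e_2}{\delta_kR'},\qquad
P_g=\sum_{j=0}^nv_{d-j}x^j,\quad Q_g=\sum_{j=0}^nw_{j+1}x^j .
$$
Right multiplication acts on $(P,Q)$ in the following ways.
\begin{itemize}
\item An element $z(\eta)\in Z$ sends it to $(zP,z^{-1}Q)$ modulo $x^d$.
\item The element $\exp(\sum_l\tau_l\,{}^t\eta^l)$ sends it to $(e^{\sigma_\tau}P,e^{-\sigma_\tau}Q)$.
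\item Multiplication by $D_K^{-1}$, together with the passage from step $k$ to step $k+1$,
replaces $x$ by $x/K$.
\end{itemize}

For $g=ua(N_j)^{-1}D_{\Xi_0}$ and $k=0$, a direct computation gives
$$
P_g=s,\qquad Q_g=\frac{2\pi}{sT}(-N_ju_{12}+\Xi_0x),\qquad s=(N_j/N)^{1/d}.
$$
Recall \eqref{alpha} and that $r_k\le\Delta$. By induction, on the supports of $f_k$,
$f_k*h_k$ and $F_k$ we have
\begin{equation}\label{supp}
P(0)\asymp1,\qquad P=P(0)+O(T^{-\ve}),\qquad PQ\equiv c+O(\Delta)\pmod{x^d}
\end{equation}
for some $c\in[1,1+H/T]$. In particular, if $g$ is distant, the supports of $F_k$ and $F_k*g$
in $\Gamma'\backslash G$ are disjoint.

\subsection{The initial norm}

Put $A_k^2=N^{-n}\Xi_k^{\mu+\rho}$.

\begin{lem}\label{initial}
We have $\|f_0\|=\|\cP f_0\|=\|\Psi\|\pq A_0$.
\end{lem}

\begin{proof}
Write $t=a(N_j)^{-1}D_{\Xi_0}$. In the coordinates $utbz$, Haar measure is
$\asymp\prod_{i<l}(t_l/t_i)\,du\,db\,dz$, and $\prod_{i<l}t_i/t_l=N_j^{-n}\Xi_0^{\mu+\rho/2}$.
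The measure $\beta_0*\nu$ has density $\pq\Xi_0^{\rho/2}$. So the $j$th part of $\Psi$ has
squared norm $\pq A_0^2\int|b_j|^2$. On its support $P(0)=(N_j/N)^{1/d}+O(r_0)$, so these
supports have bounded overlap. Thus $\|\Psi\|\pq A_0$.

It remains to show that no double coset $U'(\Z)\gamma U'(\Z)\ne U'(\Z)$ in $\Gamma$ contributes
to $\|f_0\|^2$ or $\|\cP f_0\|^2$. Its contribution is the integral of
$\Psi(\gamma g)\overline{\Psi(g)}$ over $(U'(\Z)\cap\gamma^{-1}U'(\Z)\gamma)\backslash G$.
Suppose that $g$ and $\gamma g$ both lie in the support of $\Psi$.

Since $2n^2/(2d-1)>d/2$ for $d\ge3$, we have $\Xi_0^n/N\to\infty$. Hence $t_i/t_d\to\infty$ for
all $i<d$. So every vector of $\Z^dg$ of length $O(|e_dg|)$ is a multiple of $e_dg$. As
$e_d\gamma$ is primitive and $P(0)>0$, it follows that $e_d\gamma=e_d$.

If $\gamma\in U(\Z)$, then $\gamma^{-1}e_2=e_2-\gamma_{12}e_1$. Since
$|g^{-1}e_1|/|g^{-1}e_2|\asymp N/T\to\infty$, we must have $\gamma_{12}=0$, which is excluded.

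Otherwise $\gamma=\left(\begin{smallmatrix}\gamma_1&*\\0&u\end{smallmatrix}\right)$, where $u$ is
upper unipotent, $\gamma_1\in SL_l(\Z)$ with $2\le l\le n$, and the last row of $\gamma_1$ is not
$(0,\dots,0,1)$. The real matrices of this shape with $\gamma_1=1$ form a subgroup $U_1$ of $U'$.
It is normalized by $\gamma$ and by $U'$, and conjugation by $\gamma$ changes the restriction of
$\psi'$ to it. So the integrand transforms by a non-trivial character of
$U_1(\Z)\backslash U_1$, and the integral vanishes.
\end{proof}

\section{Some estimates for the Poincar\'e series}

\subsection{Invariant differential operators}

For a polynomial $p$ on traceless matrices, let $p(\partial_X)$ be the constant coefficient
operator on $\mathfrak{sl}_d$ which multiplies $e^{\tr(\xi X)}$ by $p(\xi)$. For $1\le j\le d-2$
put $p_j(\xi)=e_d\,\xi^je_2$ and
$$\mathcal L_jF(g)=p_j(\partial_X)F(e^Xg)\big|_{X=0}.$$
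This operator commutes with right translations. Since $p_j$ is invariant under conjugation by
$\Gamma'$, it acts on functions on $\Gamma'\backslash G$.

We claim that $\mathcal L_j\Psi=\lambda_j\Psi$ for a constant $\lambda_j\in i^j\R$.
As an element of the enveloping algebra, $\mathcal L_j$ has degree $j$. Its weight is the sum
$\alpha_2+\dots+\alpha_n$ of $d-2$ simple roots. Write it in a Poincar\'e--Birkhoff--Witt basis
in which the root vectors of $U'$ act first. Among these, the simple ones act on $\Psi$ by
$-2\pi i$ and the others by $0$. The remaining basis elements have weight $\alpha_1$, $0$ or a
negative root. So a monomial which does not annihilate $\Psi$ must contain each of
$E_{23},\dots,E_{nd}$. This is impossible for $j<d-2$, and for $j=d-2$ it leaves no room for
other factors. The claim follows.

At step $k$ put
$$\cD_j=\frac{\mathcal L_j-\lambda_j}{\delta_k^2RR'\,\Xi_k^{j-1}}.$$
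The denominator equals $T\Xi_k^{j-d}/2\pi$, which increases with $k$. In terms of right
derivatives, $\cD_j$ is given at the point $g$, up to the constant term, by
\begin{equation}\label{right}
\Xi_k^{1-j}\,p(\partial_X)F(ge^X)\big|_{X=0},\qquad p(\xi)=v\,\xi^jw .
\end{equation}

Call a function \emph{tame} if it and each of its right derivatives are $O(1)$ wherever $v$ and
$w$ are bounded. Examples are $\theta_k$ and the coordinates of $v$ and $w$. Let $\cO$ be the
class of operators which are fixed polynomials in tame functions and the $\hat Y$.
It contains $\Xi_k^{-1}\partial_Y$. The operator $\cD_j$ commutes with the $\hat Y$. By
\eqref{right}, its commutator with a tame function lies in $\cO$. Hence, writing $\cD^\alpha$ for
a product of $|\alpha|$ of the $\cD_j$,
\begin{equation}\label{comm}
\cD^\alpha\cO\subset\sum_{|\alpha'|\le|\alpha|}\cO\,\cD^{\alpha'} .
\end{equation}

\begin{lem}\label{regular}
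For $|\alpha|\le d-2$ and any fixed $O\in\cO$, we have $\|\cD^\alpha f_k\|\pq A_k$ and
$\|O\cD^\alpha F_k\|\pq A_k$.
\end{lem}

\begin{proof}
The first bound implies the second, by \eqref{comm} and \eqref{av1}. For $k=0$ the first bound
follows from Lemma \ref{initial}, because $\cD_jf_0=0$. To pass from $k$ to $k+1$, apply
\eqref{av3} to $\cD^\alpha F_k$. The distant terms vanish, since the supports are disjoint.
So we get the bound $K^{-\mu-\rho}A_k^2=A_{k+1}^2$. The change in the normalization of $\cD_j$
only decreases the norms.
\end{proof}

\subsection{Distant translates}

\begin{lem}\label{far}
If $g_0$ is distant, then $\langle\cP F_k*g_0,\cP F_k\rangle\pq K^C\Sigma A_k^2$.
\end{lem}

\begin{proof}
Write $F=F_k$. By the inequality $2|ab|\le|a|^2+|b|^2$ and unfolding, it suffices to bound
$$
\int_{\Gamma'\backslash G}|F(g)|^2\mathcal N(g)\,dg,\qquad
\mathcal N(g)=\#\{\gamma\in\Gamma'\backslash\Gamma:\ \gamma gg_0\in\mathrm{supp}\,F\},
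$$
for every distant $g_0$.

In \eqref{right} substitute $\partial_Y=-2\pi i\Xi_k\ell(Y)+\Xi_k^{1/2}\hat Y$. The terms of
degree $l$ in the $\hat Y$ carry the factor $\Xi_k^{1-l/2}$, so those with $l\ge2$ lie in $\cO$.
The gradient of $p$ at $\eta$ is the traceless part $Y_j=Y_j(g)$ of
$\sum_{i=0}^{j-1}\eta^iwv\,\eta^{j-1-i}$. Hence there is a real function $\phi_j$ such that
$$\nabla_j:=\partial_{Y_j(g)}+i\phi_j\ \in\ (-2\pi i)^{1-j}\cD_j+\cO .$$
By \eqref{comm} and Lemma \ref{regular}, $\|\nabla^\alpha F\|\pq A_k$ for $|\alpha|\le d-2$.

Let $\Phi^j_\tau$ be the flow of the vector field $\partial_{Y_j(g)}$. By \eqref{supp}, at a point
$g$ of the support of $F$ we have
$$(v,w)=(s\,e_dz,\ cs^{-1}z^{-1}e_1)+O(\Delta),$$
where $s\asymp1$, $z\in Z$ and $z=1+O(T^{-\ve})$. If the error term is zero, then
$Y_j=c\,z^{-1}\,{}^t\eta^{d-j}z$. This matrix annihilates $v$ and $w$, so they are constant along
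the flow. By Gronwall's inequality, in general, for $|\tau|\le1$,
\begin{equation}\label{flow}
\Phi_\tau^jg=g\,z^{-1}\exp(c\tau\,{}^t\eta^{d-j})\,z\,(1+O(\Delta)).
\end{equation}
The Jacobians of these flows are $\asymp1$.

The derivative of $|F|^2$ along $\Phi^j$ is $2\,\mathrm{Re}(\overline F\,\nabla_jF)$. Therefore
$$|F(g)|^2\ll\int_0^1(|F|^2+|\nabla_jF|^2)(\Phi^j_\tau g)\,d\tau .$$
Apply this for $j=1,\dots,d-2$ in turn, and let $\Phi_\tau$, $\tau\in[0,1]^{d-2}$, be the
composite flow. After a change of variables we obtain
$$
\int|F|^2\mathcal N\pq A_k^2\sup_{g\in\mathrm{supp}\,F}
\int_{[0,1]^{d-2}}\mathcal N(\Phi_\tau^{-1}g)\,d\tau .
$$

Fix $g$ in the support, with $z$ as above. A coset $\Gamma'\gamma$ is determined by the pair of
integer vectors $(e_d\gamma,\gamma^{-1}e_2)$, and hence by the pair $(P,Q)$ attached to
$\gamma gz^{-1}$. Since $\mathfrak h(g)\gg\delta_k$, these $P$ and $Q$ lie in sets with mutual
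distances $\gg1/R$ and $\gg1/R'$ respectively.

Write $g_0=z_0(1+O(K^C\Delta))$ as in the definition of a distant element. Suppose that $\gamma$
is counted by $\mathcal N(\Phi_\tau^{-1}g)$, and put $\tau'_l=-c\tau_{d-l}$. By \eqref{flow},
the pair $(e^{\sigma_{\tau'}}P,e^{-\sigma_{\tau'}}Q)$ is obtained from a pair satisfying
\eqref{supp} by the action of $(zz_0)^{-1}$, up to an error $O(K^C\Delta)$. This action preserves
$P(0)$, and it preserves the product of the two polynomials modulo $x^d$. As $|z_0-1|\gg1$, it
moves the first polynomial to distance $\gg1$ from the constants. So the pair lies in
$\mathcal S$. Lemma \ref{count} now bounds the last integral by $\pq K^C\Sigma$.
\end{proof}

\section{The proof of Theorem \ref{t4}}

We have $\cP F_k=\theta_k\cdot(\cP f_k*h_k)$, so \eqref{av1} gives
$\|\cP F_k\|_{k,d^2}\pq\|\cP f_k\|$. Applying \eqref{av3} on $\cX$ and using Lemma \ref{far},
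we obtain
$$\|\cP f_{k+1}\|^2\pq K^{-\mu-\rho}\|\cP f_k\|^2+K^C\Sigma A_k^2 .$$
Since $A_{k+1}^2=K^{-\mu-\rho}A_k^2$, this can be written as
$$\frac{\|\cP f_{k+1}\|^2}{A_{k+1}^2}\pq\frac{\|\cP f_k\|^2}{A_k^2}+K^C\Sigma .$$
Thus the factors $K^C$ are added, not multiplied, from one step to the next. By
Lemma \ref{initial},
$$\|\cP(f_k*h_k)\|^2\le\|\cP f_k\|^2\pq K^C\Sigma A_k^2\qquad(0\le k\le J).$$

Apply Cauchy's inequality to each term of \eqref{identity}, and use Lemmas \ref{cusp} and
\ref{avg}. Note that $\delta_k^d=(\Xi/\Xi_k)^\rho$ and $\delta_J=1$. The square of the
modulus of the $k$th term is
$$
\pq K^C\Sigma\,N^{-n}\Xi_k^{\mu+\rho}\cdot\delta_k^d\,\Xi_k^{-\mu}
=K^C\Sigma\,N^{-n}\Xi^\rho .
$$
Hence $|S|^2\pq K^C\Sigma\,\Xi^\rho$. This is \eqref{goal}, and Theorem \ref{t4} is proved.

\section{Proofs of Theorems \ref{t1}--\ref{t3} and Corollary \ref{c1}}

Negative values of $t$ are handled by replacing $\pi$ with $\tilde\pi$. For $t\asymp T$, the
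approximate functional equation \cite[Theorem 5.3]{IK}, a dyadic partition of unity and
Cauchy's inequality give
$$
|L(\tfrac12+it)|^2\ll T^{O(\ve)}\Bigl(1+\sum_N\int_{|u|\le T^\ve}|S_N(t+u)|^2du\Bigr).
$$
Here $V$ is fixed and $N\le T^{d/2+\ve}$ runs over powers of $2$.
Theorem \ref{t3} and Corollary \ref{c1} now follow from Theorem \ref{t4}(i).

Covering $[T,2T]$ by $O(T^{1/(2d-1)})$ short intervals gives Theorem \ref{t1} for $d\ge5$.
For $d=4$ use Theorem \ref{t4}(ii).

We turn to Theorem \ref{t2}, and write $\kappa=\kappa_d$. Let $1/2\le\sigma\le1$ and
$T\le t\le2T$. Up to $O(1)$, the value $L(\sigma+it)$ is a sum of $O(\log T)$ terms
$N^{1/2-\sigma}S_N(t)$ with $N\le T^{d+1}$ and a suitable $V$. Mellin inversion and
Theorem \ref{t1} give $\int_T^{2T}|S_N|^2\ll T^{\kappa+\ve}$. The mean value theorem gives the
bound $(T+N)T^\ve$. Therefore
\begin{equation}\label{strip}
\int_T^{2T}|L(\sigma+it)|^2dt\ll T^\ve\max_NN^{1-2\sigma}\min(T+N,T^\kappa)
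\ll T^\ve\bigl(T+T^{2\kappa(1-\sigma)}\bigr).
\end{equation}
This proves the last assertion of Theorem \ref{t2}.

For $d\ge5$ put $\beta=1-1/\kappa$. Then \eqref{strip} is $O(T^{2-\delta})$ for each
$\sigma>\beta$, with some $\delta>0$. For $d=4$ put $\beta=1/(4-\kappa)=28/57$. If
$\beta<\sigma\le1/2$, the functional equation and \eqref{strip} give the bound
$T^{4(1-2\sigma)+2\kappa\sigma+\ve}$, which is again $O(T^{2-\delta})$.

So in both cases $L(s)/s$ belongs to the Hardy space $H^2$ of each half-plane
$\mathrm{Re}\,s>\sigma$ with $\sigma>\beta$. For $\mathrm{Re}\,s>1$ it equals
$\int_1^\infty(E(y)+L(0))y^{-s-1}dy$. By the Paley--Wiener theorem,
$$\int_1^\infty|E(y)|^2y^{-2\sigma-1}dy<\infty\qquad(\sigma>\beta).$$
Thus $\int_1^T|E(y)|^2dy\ll T^{1+2\beta+\ve}$, which completes the proof of Theorem \ref{t2}.

\section{Some applications of our main results}

\subsection{Some functions of degree $4$}

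{\bf Example 1.} Let $f$ and $g$ be distinct primitive holomorphic cusp forms for $SL_2(\Z)$.
By Ramakrishnan \cite{Ra}, $L(s,f\otimes g)$ is cuspidal of degree $4$. Hence
$$
\int_0^T|L(\tfrac12+it,f\otimes g)|^2dt\ll T^{55/28+\ve},\qquad
\int_1^T|E(y)|^2dy\ll T^{113/57+\ve}.
$$
In particular $E(y)\ll y^{1/2-1/114+\ve}$ outside a set of density zero.

\medskip
\noindent{\bf Example 2.} The same bounds hold for the symmetric cube of any holomorphic or
Maass Hecke cusp form for $SL_2(\Z)$, by Kim and Shahidi \cite{KS}.

\subsection{Some functions of higher degree}

{\bf Example 3.} Let $f$ be a primitive holomorphic cusp form for $SL_2(\Z)$. By Newton and
Thorne \cite{NT}, $L(s,\mathrm{sym}^kf)$ is cuspidal of degree $k+1$. For $k\ge4$ we obtain
\begin{gather*}
\int_0^T|L(\tfrac12+it,\mathrm{sym}^kf)|^2dt\ll T^{\frac{k+1}2-\frac{k-3}{4k+2}+\ve},\\
L(\tfrac12+it,\mathrm{sym}^kf)\ll(1+|t|)^{\frac{k+1}4-\frac{k-1}{8k+4}+\ve},\qquad
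\int_1^T|E(y)|^2dy\ll T^{3-\frac{4k+2}{k^2+k+2}+\ve}.
\end{gather*}

\end{document}
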